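\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\usepackage{hyperref}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem*{Claim}{Claim}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\cR{{\mathcal R}}
\def\cP{{\mathcal P}}

\begin{document}

\title{On the infiniteness of sinks for structurally stable flows\footnote{2020 Mathematics Subject Classification. 37C20, 37C10, 37E20}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the $C^r$ stability conjecture for flows is false for every $r>1$. Every closed three-dimensional manifold carries a $C^\infty$ vector field which is $C^r$ structurally stable and has infinitely many sinks. Thus the finiteness theorem of Liao \cite{Lia89} for star flows and the stability theorem of Hayashi \cite{Hay97} are special to the $C^1$ topology.
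\end{abstract}

\section{Introduction}

This paper gives a counterexample to the stability conjecture of Palis and Smale \cite{PaS70} for flows, in every $C^r$ topology with $r>1$.

Let $M$ be a closed smooth manifold. Two vector fields on $M$ are \emph{topologically equivalent} if a homeomorphism of $M$ sends the oriented orbits of one onto those of the other. A vector field is \emph{$C^r$ structurally stable} if it is topologically equivalent to all vector fields in a $C^r$ neighborhood. When $r$ is not an integer we use the H\"older norm. By a \emph{sink} we mean a hyperbolic attracting periodic orbit.

The \emph{$C^r$ stability conjecture} asserts that a $C^r$ structurally stable vector field satisfies Axiom A and the strong transversality condition. The converse is a theorem of Robinson \cite{Rob74}. By the spectral decomposition theorem, an Axiom A vector field has only finitely many sinks.

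\begin{theoremalph}\label{Thm:main}
Let $M$ be a closed three-dimensional manifold and let $0<\alpha<1$. There is a $C^\infty$ vector field $X$ on $M$ with infinitely many sinks, such that every vector field sufficiently $C^{1+\alpha}$ close to $X$ is topologically equivalent to $X$.

In particular, the $C^r$ stability conjecture for flows is false on $M$ for every $1<r\le\infty$.
\end{theoremalph}

For $r=1$ the conjecture is true. The finiteness of sinks was one of the first steps towards it. That step is due to Pliss \cite{Pli72} when there are no singularities, and to Liao \cite{Lia89} for star vector fields with singularities. The $C^1$ conjecture was proved by Ma\~n\'e \cite{Man88} for diffeomorphisms, by Hu \cite{Hu94} for three-dimensional flows, and by Hayashi \cite{Hay97} for all flows; see also Wen \cite{Wen96}. For $r>1$ we know of no published proof or counterexample; see \cite{Puj08} for a discussion. Infinitely many sinks occur in the locally generic systems of Newhouse \cite{New74} and in the families of Berger \cite{Ber16}, but these come from homoclinic tangencies and are not structurally stable.

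The argument of Pliss and Liao has two parts. First, $C^1$ perturbations show that the sinks of a stable system contract at a uniform rate. Second, uniform sinks are finite in number. Yang and Zhang \cite{YaZ13} proved the second part without any stability assumption, when the singularities are hyperbolic or sectionally dissipative. Theorem~\ref{Thm:main} shows that the first part has no substitute for $r>1$. All singularities and periodic orbits of all vector fields near $X$ are hyperbolic, so $X$ is also a star vector field in the $C^{1+\alpha}$ sense.

In our example an unstable separatrix of a saddle-focus returns closer and closer to the singularity, after $1,2,4,8,\dots$ turns. Cascades of homoclinic doublings were studied by Kokubu, Komuro and Oka \cite{KKO96} and by Homburg, Kokubu and Naudot \cite{HKN01}, and through renormalization by Homburg and Young \cite{HoY01}. In those works the cascade is a bifurcation phenomenon. Two obstacles stand in the way of a structurally stable cascade.
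\begin{itemize}
\item Renormalization magnifies the error in the position of the separatrix. We use the two eigenvalue parameters of the saddle-focus to cancel the two large coefficients of a Fredholm determinant. This gives an \emph{attracting} periodic orbit of the doubling operator.
\item Saddle-foci produce moduli of topological equivalence, as in \cite{Tog87}. Here stable manifolds spiral towards the singularity and turn back, and an equivalence must respect the order of the angles at which they turn. We prove that for almost every parameter this order is locally constant, and that it is the only obstruction.
\end{itemize}

\section{Preliminaries}

\subsection{The linearization at a saddle-focus}

Throughout the paper $\mu=\rho+i\omega=1+\lambda$ and $\lambda=\varepsilon+i\omega$, where $\omega>0$ and $|\varepsilon|$ are small. Consider
\begin{equation}\label{e:linear}
\dot x=x,\qquad \dot w=-\mu w,\qquad (x,w)\in\RR\times\CC .
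\end{equation}
The orbit of $(x,e^{i\psi})$, $0<x<1$, meets the plane $\{x=1\}$ at
$$w=P(x,\psi):=x^\mu e^{i\psi}.$$

The next lemma is a case of theorems of Hartman \cite{Har60} and Newhouse \cite{New17}. We include a proof because the exponent must not depend on $\omega$.

\begin{Lemma}\label{Lem:linear}
Let $\beta=\alpha/4$ and let $\rho$ be close to $1$, depending only on $\alpha$. Let $Y$ be $C^{1+\alpha}$ close to \eqref{e:linear} on the ball of radius $100$. Then on the ball of radius $2$ a constant multiple of $Y$ is conjugate to \eqref{e:linear} with a nearby $\mu$, by a diffeomorphism which is $C^{1+\beta}$ close to the identity.
\end{Lemma}

\begin{proof}
After an affine change of coordinates and a constant change of time, the time-one map is $f=L+\phi$, where $L=\operatorname{diag}(e,e^{-\mu})$ and $\phi=(\phi^u,\phi^s)$ is $C^{1+\alpha}$ small with zero $1$-jet at $0$. Straighten the stable and unstable manifolds. On them linearize $f$ by $\lim L^{-k}f^k$ and $\lim L^kf^{-k}$; these limits exist in $C^{1+\alpha}$ because $L$ is conformal there. After a cut-off, $\phi$ is small, has compact support, and vanishes on $\{x=0\}\cup\{w=0\}$. The map
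$$h=\Big(x+\sum_{k\ge0}e^{-k-1}\phi^u\circ f^k,\quad w-\sum_{k\ge1}e^{-\mu(k-1)}\phi^s\circ f^{-k}\Big)$$
satisfies $hf=Lh$. On a bounded set, the $C^0$ and $C^{1+\alpha}$ norms of $\phi\circ f^{\pm k}$ are at most small multiples of $e^{(-1+\iota)k}$ and $e^{(1+\alpha+\iota)k}$. Here $\iota$ is small if $\phi$ and $\rho-1$ are. By interpolation the $C^{1+\beta}$ norm is at most a small multiple of $e^{(1-\alpha/8+\iota)k}$. So $h$ is $C^{1+\beta}$ close to the identity. If $L^t$ and $f^t$ denote the two flows, then $\int_0^1L^{-t}hf^t\,dt$ conjugates them.
\end{proof}

\subsection{The doubling operator}

Let $D=[-\frac14,\frac94]+i[-\frac14,\frac14]$. A \emph{link} is a $C^1$ map $u=(\xi,\eta):D\to\RR^2$ with $u(0)=(1,0)$. It describes, in normalized coordinates, the passage from the exit plane back to the entrance cylinder. The return map to the exit plane is $T=P\circ u=\xi^\mu e^{i\eta}$, and $T(0)=1$. If $z=\xi(1)$ is positive and small, we put $q=T(1)$ and define the link
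$$\cR u(w)=\big(z^{-1}\xi(T(qw)),\ \eta(T(qw))-\eta(1)\big).$$
Its return map is $q^{-1}T^2(qw)$.

The condition $\eta=0$ is preserved by $\cR$, and we identify such a link with $\xi$. Write $\xi(w)=1+\Re(Cw)+\nu(w)$, where $\nu$ has zero $1$-jet at $0$, and put $f(x)=\xi(x^\mu)$. Then
\begin{equation}\label{e:R}
\cR\xi(w)=z^{-1}f(\xi(z^\mu w)),\qquad C(\cR\xi)=f'(1)\,C\,z^\lambda .
\end{equation}

\subsection{A lemma of Schoenflies type}

Let $L\subset[a,b]$ be closed and contain $a$ and $b$. A simple arc $\gamma:[a,b]\to\RR^2$ is \emph{adapted} to $L$ if $\gamma(x)\in\{x\}\times\RR$ for $x\in L$, and $\gamma(x)\notin L\times\RR$ for $x\notin L$.

\begin{Lemma}\label{Lem:arcs}
Let $\gamma_0,\gamma_1$ be disjoint adapted arcs. There is an embedding $k:[a,b]\times[0,1]\to\RR^2$ with $k(\cdot,0)=\gamma_0$, $k(\cdot,1)=\gamma_1$, and $k(x,t)=(1-t)\gamma_0(x)+t\gamma_1(x)$ for $x\in L$.
\end{Lemma}

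\begin{proof}
For a gap $(x,x')$ of $L$, the prescribed values on the boundary of $[x,x']\times[0,1]$ form a Jordan curve in $[x,x']\times\RR$. Extend them by the Schoenflies theorem. To get continuity where gaps accumulate, we treat short gaps with more care. There is $t_0$, tending to $0$ with $x'-x$, such that the segments from $k(x,t)$ to $k(x',t)$ miss both arcs for $t_0\le t\le1-t_0$. Let $k(\cdot,t)$ be affine for these $t$. Apply the Schoenflies theorem only to the two remaining pieces, whose images have small diameter.
\end{proof}

\section{The attracting cycle of the doubling operator}

Put
$$Z=e^{-\pi/\omega},\qquad b=-\varepsilon/\omega,\qquad c=2\pi b/\omega^2 .$$
We use $(c,\omega)$ as parameters, with $c$ near $1$. Thus $\varepsilon=O(\omega^3)$. Until Subsection~\ref{s:holder} the constants in $O(\cdot)$ and $\asymp$ are absolute.

\subsection{The scalar model}

We look for orbits $\xi_j$ of $\cR$ with $C_j$ and $f_j'(1)$ near $-1$, on which $z_j^\lambda$ makes half a turn. Let $H(C)=\log|C|+b\arg(-C)$. The second equation in \eqref{e:R} follows from the two real equations
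\begin{align}
\omega\log z_j&=-\pi+\arg(-C_{j+1})-\arg(-C_j),\label{e:z}\\
H(C_{j+1})&=H(C_j)+\log|f_j'(1)|+\pi b.\label{e:H}
\end{align}
If we neglect $z$ and $\nu$, then $\xi(1)=z$ gives $C=-(1+it)$ with $t$ real. We use two more coordinates $\tau$ and $s\approx\tau$, defined by
$$t=-b-\omega\tau,\qquad s^2=\int_0^\tau\frac{2v\,dv}{1+(b+\omega v)^2}.$$
Then $f'(1)=-(1+\omega^2\tau)$, and $H(C)-\omega^2s^2/2$ is independent of $s$. So \eqref{e:H} becomes $s_{j+1}^2=\Phi(s_j,c)$, where
\begin{align*}
\Phi(s,c)&=s^2+2\omega^{-2}\log(1+\omega^2\tau)+c\\
&=s^2+2s+c+\omega^2(s^3/2-s^2)+O(\omega^3).
\end{align*}
This function is analytic in $(s,c,\omega)$, also at $\omega=0$. Its minimum in $s$ vanishes when $c=c_*(\omega)=1+\frac32\omega^2+O(\omega^3)$. Hence $\Phi(s,c_*)=U(s)^2$ on $[-3,3]$, with $U$ analytic and
$$U(s)=s+1+\tfrac14\omega^2(s^2-3s+3)+O(\omega^3).$$
The model dynamics is $s\mapsto\pm U(s)$. We use the two compositions
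\begin{align*}
A(s)&=U(-U(s))=-s+\omega^2(1+2s)+O(\omega^3),\\
B(s)&=U\big(U(-U(U(s)))\big)=-s+4\omega^2(1+s)+O(\omega^3).
\end{align*}
These expansions can be differentiated. The map $A$ is a decreasing contraction with fixed point $e_A=\omega^2/2+O(\omega^3)$.

Let $k$ be a large absolute constant, fixed below. Let $n\equiv3\pmod 6$ be large, and suppose $n\omega^2\le2$. The map $\Psi=A^n\circ B$ satisfies $0<\Psi'\le e^{-n\omega^2}$ on $[-\frac14,\frac14]$, and
$$\Psi(0)=\tfrac12\omega^2\big(1-7e^{-2n\omega^2}+O(\omega)\big).$$
So it has a fixed point $e_0(\omega)=O(1/n)$, and $\Psi(0)$ changes sign as $\omega$ grows. Let $\omega_+$ be the least positive $\omega$ with $\Psi(0)=\omega^k$, and let $\omega_-$ be the greatest $\omega<\omega_+$ with $\Psi(0)=-\omega^k$. Then
\begin{equation}\label{e:e0}
e_0\le2\omega^k\ \text{ on }(0,\omega_+],\qquad |e_0|\le2\omega^k\ \text{ on }[\omega_-,\omega_+].
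\end{equation}
Put $e_i=A^{i-1}(B(e_0))$ for $1\le i\le n+1$, so that $e_{n+1}=e_0$. Writing out the factors $\pm U$ of $\Psi$, we get a sequence $\bar s_{j+1}=\pm U(\bar s_j)$ of period $N=2n+4$ with $\bar s_0=e_0$. Its terms are within $O(1/n)$ of
$$0,\ 1,\ -2,\ -1,\ 0,\ -1,\ 0,\ -1,\ \dots,\ 0,\ -1.$$
We call these integers the \emph{types} of $j=0,\dots,N-1$. Indices of periodic objects are read modulo $N$.

\begin{Lemma}\label{Lem:model}
For $0<\omega\le\omega_+$ and $1\le i\le n$ one has $(-1)^{i+1}e_i\ge\omega^4$. The functions $\bar s_j(\omega)^2$, $0\le j<N$, are analytic on $[0,\omega_+]$, and no two of them are identical.
\end{Lemma}

\begin{proof}
By \eqref{e:e0}, $e_1>e_A$. So $e_i>e_A$ for odd $i$, and $e_2<e_4<\dots<e_{n+1}=e_0$. Moreover $e_A-e_{n-1}\ge(1+3\omega^2)(e_A-e_0)$, which gives $e_{n-1}\le-\omega^4$.

The function $\omega^{-2}(\Psi(s)-s)$ is analytic, and equals $-3-(2n+4)s$ at $\omega=0$. So $e_0$ is analytic on $[0,\omega_+]$, with $e_0(0)=-3/(2n+4)$.

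The terms of type $0$ are the $e_i$, those of type $-1$ are the $U^{-1}(e_i)$, and the term of type $1$ is $-U^{-1}(A(e_0))$. The points $e_1,\dots,e_{n+1},A(e_0)$ are distinct, since they lie on a non-constant orbit of a contraction. It remains to exclude $e_i+e_l\equiv0$. If $i$ and $l$ have the same parity, evaluate at $\omega=0$. If $i$ is odd and $l$ is even, the expansion of $A$ gives, as $\omega\to0$,
$$\omega^{-2}(e_i+e_l)\to1+\frac{3(l-i)}{n+2}.$$
This is not zero because $3$ does not divide $n+2$.
\end{proof}

\subsection{The cycles}

Let $\mathcal A$ be the Hilbert space of real power series $\sum a_{lm}(\Re w)^l(\Im w)^m$ with $\sum a_{lm}^2\,10^{2(l+m)}<\infty$. Suppose $z\asymp Z$, $C$ is near $-1$ and $\nu$ is small in $\mathcal A$. Then $f(\xi(z^\mu w))$ is holomorphic and bounded on a complex bidisc of radius $\asymp Z^{-1}$. By Cauchy's inequality,
\begin{equation}\label{e:cauchy}
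\text{the part of degree $m$ of $z^{-1}f(\xi(z^\mu w))$ has norm at most $Z^{-1}\,O(Z)^m$}
\end{equation}
for $m\ge1$. This remains true when $\log z$, $\Re C$, $\Im C$ and $\nu$ vary independently in small complex balls of fixed radius.

Consider the connected set of parameters
$$\cP=\{(\omega,s_0):\ 0<\omega\le\omega_+,\ |s_0-e_0(\omega)|\le\omega^{k-1}\}.$$

\begin{Proposition}\label{Pro:cycles}
For $(\omega,s_0)\in\cP$ there are $c$ and an $N$-periodic orbit $\xi_j\in\mathcal A$ of $\cR$, depending analytically on $(\omega,s_0)$, such that
$$z_j\asymp Z,\qquad C_j=-(1+it_j)+O(Z),\qquad \nu_j=O(Z),$$
where $t_j=-\Im C_j$. The corresponding numbers $s_j$ satisfy
\begin{gather}
s_{j+1}^2=\Phi(s_j,c)+O(Z\omega^{-2}),\label{e:s}\\
|s_j-\bar s_j|+|c-c_*|\le\omega^{-K}(|s_0-e_0|+Z),\label{e:close}
\end{gather}
with an absolute constant $K$ independent of $k$. Each $\xi_j$ is a function of $\Re(C_jw)$.
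\end{Proposition}

\begin{proof}
First regard $c$ and all $s_j$ as given. Put $C_j=-(1+it_j)+\zeta_j$, define $z_j$ by \eqref{e:z}, and consider the system
$$\zeta_j=z_j-\nu_j(1),\qquad \nu_{j+1}=\text{the nonlinear part of }z_j^{-1}f_j(\xi_j(z_j^\mu w)).$$
By \eqref{e:cauchy}, the right sides are holomorphic and $O(Z)$ for $(\zeta,\nu)$ in the complex ball of radius $\omega$. They define a contraction of the ball of half that radius. So there is a solution of size $O(Z)$, holomorphic in $(c,s_j)$ on a domain of fixed size. It satisfies $\xi_j(1)=z_j$. The only equations left are \eqref{e:H}, and they have the form \eqref{e:s}.

We solve these for $c,s_1,\dots,s_{N-1}$. Linearize $s_{j+1}^2=\Phi(s_j,c)$ at $(\bar s,c_*)$ with $s_0$ fixed. The first $N-1$ equations give
$$\delta s_{j+1}=\pm U'(\bar s_j)\,\delta s_j+\frac{\partial_c\Phi}{2\bar s_{j+1}}\,\delta c .$$
Products of at most $N$ factors $U'$ are $\asymp1$, since $N\omega^2=O(1)$. After substitution in the last equation, the coefficient of $\delta c$ is
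$$\partial_c\Phi+e_0\sum_{j=1}^{N-1}\frac{d_j}{\bar s_j},$$
where $|d_j|\asymp1$ and the sign of $d_j$ is the product of the signs from step $j$ onwards. If $\bar s_j=e_i$, this sign is $(-1)^i$. By Lemma~\ref{Lem:model} the corresponding term is negative, and its size is at least a constant times $n$. The other terms are $O(1)$. So the sum is negative, and it is $O(\omega^{-6})$. By \eqref{e:e0} the coefficient is at least $1/2$.

Hence the inverse of the linearized system is bounded, in the maximum norm, by a fixed power of $1/\omega$. The second derivatives of the equations are bounded. For $k$ large, the contraction mapping theorem gives an analytic solution satisfying \eqref{e:close}. We fix such a $k$ with $k\ge2K+10$.

By \eqref{e:R}, the oscillation of the direction of $\nabla\xi_{j+1}$ on a disc about $0$ equals that of $\nabla\xi_j$ on a much smaller disc. By periodicity it is zero. This proves the last statement.
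\end{proof}

\subsection{The spectrum}

\begin{Proposition}\label{Pro:sink}
If $n$ is large, there is a non-empty open subset of $\cP$ on which $D\cR^N(\xi_0)$ has spectral radius less than $1$ on $\{v\in\mathcal A:v(0)=0\}$.
\end{Proposition}

\begin{proof}
Near $\xi_j$ we use the coordinates $(y,t,\nu)$, where $y=\log z$ and $C=-(1+it)+e^y-\nu(1)$. Let $\mathsf D$ be the diagonal operator which multiplies $y$ by $Z^{-1}$, $t$ by $1$, and the terms of degree $m\ge2$ by $Z^{-1}(K_1Z)^m$. If the absolute constant $K_1$ is large, \eqref{e:R} and \eqref{e:cauchy} give
$$D\cR(\xi_j)=\mathsf D\mathsf K_j,\qquad \|\mathsf K_j\|=O(1).$$
Let $C'$ be the coefficient of $\cR\xi$. Up to $O(Z)$, the first two rows of $\mathsf K_j$ are $(Z/z_{j+1})\,d\Re C'$ and $-d\Im C'$, and
$$\partial_y\log C'=\lambda,\qquad \partial_t\log C'=\frac{i}{1+it}-\frac{\omega}{1+\omega^2\tau}.$$
Note that $\Re(\lambda C')=-\omega^2\tau_{j+1}+O(Z)$, and that $\Im(\bar\lambda\zeta)=-\omega(\Re\zeta+b\Im\zeta)$ for all $\zeta\in\CC$. So the leading principal minors of $\mathsf K_j$ of orders one and two are
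\begin{equation}\label{e:minors}
m_{1,j}=-a_j\omega^2s_{j+1}+O(Z),\qquad m_{2,j}=-a'_j\omega^2\partial_s\Phi(s_j,c)+O(Z),
\end{equation}
with positive factors $a_j,a_j'\asymp1$. The whole first column of $\mathsf K_j$ is $O(\omega)$. For its $\nu$-part this holds because $x^\mu=x+O(\omega)$ near $1$, so that $f(\xi(z^\mu w))$ is within $O(\omega)$ of an affine function on the bidisc used for \eqref{e:cauchy}.

The operator $\mathsf M=D\cR^N(\xi_0)$ is of trace class. Its non-zero eigenvalues are the inverses of the zeros of the Fredholm determinant (see \cite{Sim05})
$$\det(1-\zeta\mathsf M)=1+\sum_{l\ge1}(-\zeta)^lc_l,\qquad c_l=\operatorname{tr}\wedge^l\mathsf M .$$
In computing $c_l$ we may replace each factor $\mathsf D\mathsf K_j$ by $\mathsf M_j=\mathsf D^{1/2}\mathsf K_j\mathsf D^{1/2}$. From the entries of $\mathsf D$ we obtain, in the trace norm,
\begin{align*}
\wedge^l\mathsf M_j&=Z^{-1}\big(m_{l,j}\pi_l+O(Z^{1/2})\big)&&(l=1,2),\\
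\wedge^3\mathsf M_j&=O(\omega),\\
\wedge^l\mathsf M_j&=O(Z)^{l-3}&&(l\ge4).
\end{align*}
Here $\pi_1,\pi_2$ are the orthogonal projections onto $\partial_y$ and $\partial_y\wedge\partial_t$. For $l=3$ we used the estimate of the first column: up to $O(Z)$, the operator $\wedge^3\mathsf D$ is a bounded multiple of the projection onto three vectors which all contain the factor $\partial_y$. It follows that $\sum_{l\ge3}|c_l|<1$. So it suffices to find a parameter with $c_1=c_2=0$.

For $l=1,2$, if all $|m_{l,j}|$ exceed a fixed power of $\omega$, then
\begin{equation}\label{e:sign}
c_l=Z^{-N}(1+o(1))\prod_jm_{l,j},
\end{equation}
because $N=O(\omega^{-2})$ and $Z$ is exponentially small. Consider the box
$$\omega_-\le\omega\le\omega_+,\qquad |s_0|\le\omega^{k+1},$$
which lies in $\cP$. On it $U(s_{N-1})=O(\omega^{k-K})$ by \eqref{e:close}. The last of the equations \eqref{e:s} then gives $c-c_*=O(\omega^{2k-2K})$. The other equations give $s_{j+1}=\pm U(s_j)+O(\omega^{2k-2K-4})$, and therefore
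$$U(s_{N-1})=\Psi(0)+O(\omega^{k+1}).$$
Also $\partial_s\Phi=2UU'+O(\omega^{k+1})$. By Lemma~\ref{Lem:model}, the numbers $s_{j+1}$ and $U(s_j)$ with $0\le j<N-1$ have size at least $\omega^4/2$ on the box, and keep their signs. So \eqref{e:minors} and \eqref{e:sign} show that $c_1$ has opposite signs on the sides $s_0=\pm\omega^{k+1}$, and that $c_2$ has opposite signs on the sides $\omega=\omega_\pm$. The Poincar\'e--Miranda theorem gives a common zero.
\end{proof}

\subsection{The attraction in the H\"older topology}\label{s:holder}

Take a parameter as in Proposition~\ref{Pro:sink}. The cycle persists for nearby $\mu$, and each of its elements remains a function of one linear form. Denote the corresponding links by $u_j^\mu$. Let $\|\cdot\|$ and $|\cdot|$ be the $C^{1+\beta}$ and $C^1$ norms on $D$.

\begin{Proposition}\label{Pro:holder}
Let $n$ be large, depending on $\beta$. There are $K'>0$ and $\theta<1$ with the following property. If $\mu$ is near the chosen value and $u$ is a link with $\|u-u_0^\mu\|$ small, then all $\cR^ju$ are defined and
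$$\|\cR^ju-u_j^\mu\|\le K'\theta^j\|u-u_0^\mu\|.$$
\end{Proposition}

\begin{proof}
Let $\mathsf L_j$ be the formal derivative of $\cR$ at $u_j^\mu$. For small $v$ we have, with constants depending on the cycle,
\begin{align}
\|\cR(u_j^\mu+v)-u_{j+1}^\mu\|&\le\tfrac12\|v\|+O(|v|),\label{e:LY}\\
|\cR(u_j^\mu+v)-u_{j+1}^\mu-\mathsf L_jv|&=O(\|v\|^{1+\beta}).\label{e:rem}
\end{align}
Indeed, differentiate the definition of $\cR$ in $w$. The derivative $Dv$ appears twice, evaluated at $qw$ and at $T(qw)$. Both maps have Lipschitz constant at most an absolute multiple of $Z$. The coefficients of $Dv$ are bounded by an absolute constant, since $|q|\asymp z$. So the H\"older seminorm of $Dv$ enters with a factor at most an absolute multiple of $Z^\beta$. All other terms are $O(|v|)$, because $u_j^\mu$ is smooth. This gives \eqref{e:LY}. The same formula gives \eqref{e:rem}, since the two points move by $O(|v|)$.

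Inequality \eqref{e:LY} also holds for $\mathsf L_jv$, and also with $\beta/2$ in place of $\beta$. Let $\mathsf L=\mathsf L_{N-1}\cdots\mathsf L_0$ act on the closure $\mathcal E$ in $C^{1+\beta/2}$ of the pairs in $\mathcal A^2$ vanishing at $0$. Hennion's theorem \cite{Hen93} says that an operator has essential spectral radius at most $r$ if $\|\mathsf L^mv\|\le r^m\|v\|+K_m|v|$ for all $m$, where the unit ball is totally bounded for the weaker norm $|\cdot|$. So $\mathsf L$ has essential spectral radius less than $1$ on $\mathcal E$.

On $\mathcal A^2$ the operator $\mathsf L$ is triangular. One diagonal block is $\mathsf M$, and the other has norm $O(Z)$. So $\mathsf L^mv\to0$ on a dense subspace of $\mathcal E$. The spectral projection belonging to eigenvalues of modulus at least $1$ must then vanish. Since $\mathcal E$ contains all $C^{1+\beta}$ pairs vanishing at $0$, the quotient $|\mathsf L^mv|/\|v\|$ tends to $0$ uniformly in $v$.

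Put $v_j=\cR^ju-u_j^\mu$. By \eqref{e:rem}, on any fixed time interval $v_j$ differs in $C^1$ from the linear orbit of $v_0$ by $o(\|v_0\|)$. By \eqref{e:LY},
$$\|v_{mN}\|\le2^{-mN}\|v_0\|+O\Big(\sum_{j<mN}2^{j-mN}|v_j|\Big).$$
This is at most $\|v_0\|/2$ if $m$ is large and $v_0$ is small. With $m$ fixed, these estimates are uniform for nearby $\mu$. Iterating proves the proposition.
\end{proof}

\section{The turning angles of stable manifolds}

\subsection{The interval maps}

In this section the parameter is any point of $\cP$, and $n$ is large. We often omit the index $j$. We have
$$f(x)=1-x\,g(\log x)+O(Zx^2),\qquad g(v)=|C|e^{\varepsilon v}\cos(\omega v+\arg(-C)).$$
Define $v_0$ by $\omega v_0+\arg(-C)=-\pi/2$, and put $x_1=e^{v_0-1/2}\asymp Z^{1/2}$.

\begin{Lemma}\label{Lem:interval}
The map $f=f_j$ has the following properties.
\begin{enumerate}
\item $f'\le-\omega/3$ on $[x_1,2]$. On $[2z,x_1]$ one has $f\ge1+3z/2$ and $f\circ f<0$.
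\item $f$ has a fixed point near $1/2$. For the types $0,\pm1$ it is hyperbolic and repelling, and is the only periodic point of $f|[x_1,2]$. For the type $-2$ it is hyperbolic and attracting, and there is exactly one other periodic orbit. That orbit is hyperbolic and repelling, and is close to $\{x_*,1-x_*\}$ for a constant $x_*\in(0.08,0.1)$.
\item Let $\varphi=\varphi_j$ be the inverse of $f|[x_1,2]$. The intervals $\varphi^m([-2z,2z])$, $m\ge0$, are disjoint and converge to the set $\Sigma_j$ of repelling periodic points. On $[-2z,2z]$,
$$z\,|(\varphi^m)'|\le r_m:=Z^{1/3}e^{-\omega^3m}.$$
\end{enumerate}
\end{Lemma}

\begin{proof}
The first estimate follows from $f'=-(g+g')+O(Zx)$. On $[2z,x_1]$ the value $g(\log x)$ is negative. It is close to $-1$ for $x\le4z$, at most $-1/2$ for $x\le Z^{3/4}$, and at most $-\omega/3$ throughout. With $f(1)=z$ this proves (1).

On compact subsets of $(0,1)$ we have, in $C^1$,
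$$f(x)=1-x-\omega^2p(x)+O(\omega^4),\qquad f^2(x)=x+\omega^2V(x)+O(\omega^4),$$
where $f^2=f\circ f$ and
$$p(x)=x\big(\tau\log x-\tfrac12\log^2x\big),\qquad V(x)=p(x)-p(1-x).$$
The function
$$x(1-x)V''=(\tau-1)(1-2x)-(1-x)\log x+x\log(1-x)$$
is strictly convex on $(0,\frac12]$ and vanishes at $\frac12$. So $V''$ has at most one zero in $(0,\frac12)$. Since $V(0)=V(\frac12)=0$, the function $V$ has at most one zero there, counted with multiplicity. It is negative near $0$, and
$$V'(\tfrac12)=2\tau(1-\log2)+2\log2-\log^22$$
is positive for $\tau=0,\pm1$ and negative for $\tau=-2$. So there is no zero in the first three cases, and one simple zero $x_*$ in the last. For $\tau=-2$ one computes $V(0.08)<0<V(0.1)$.

Let $x_0$ be a small absolute constant. For $x\in[x_1,x_0]$ we have $g'\ge\omega^2$ and $|f'(1)|g\le1-2\omega^2$ at $\log x$. Since $f''=O(\omega^2)$ near $1$,
\begin{equation}\label{e:f2}
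f^2(x)=z+|f'(1)|\,x\,g(\log x)+O(\omega^2x^2),
\end{equation}
and the derivative of the remainder is $O(\omega^2x)$. Therefore
\begin{equation}\label{e:drift}
f^2(x)\le(1-\omega^2)x,\qquad x\,(f^2)'(x)\ge f^2(x)\qquad\text{on }[x_1,x_0].
\end{equation}
This completes (2).

The intervals in (3) are disjoint because $\varphi$ is injective and its image misses $[-2z,2z]$. The even ones increase to the least fixed point of $f^2$, and the odd ones decrease to the greatest. Follow an even one forwards under $f^2$. In a fixed neighborhood of $\Sigma_j$ each step expands by at least $1+\mathrm{const}\cdot\omega^2$. Then $O(\omega^{-2})$ steps with derivative $1+O(\omega^2)$ lead to $[x_1,x_0]$. By \eqref{e:drift}, $O(\omega^{-3})$ further steps with total derivative at least $x_1$ lead to $\varphi^2([-2z,2z])$. The last step has derivative at least $\omega/4$. Since $z/x_1\asymp Z^{1/2}$, this proves (3).
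\end{proof}

Let $I_j$ be either $\Sigma_j$, or a union of small closed intervals about the points of $\Sigma_j$. In the second case we require that $\varphi_j(I_j)\subset\operatorname{int}I_j$, and that $\partial I_j$ miss the intervals in (3). Since the maps $x\mapsto\varphi_j^m(z_jx)$ are uniform contractions, there is a unique $N$-periodic family of compact sets $W_j\subset[-2,2]$ with
$$W_j=I_j\cup\bigcup_{m\ge0}\varphi_j^m(z_jW_{j+1}).$$
We have $W_j\subset[0,\varphi_j(0)]$ and $\varphi_j(0)<1+3z_j/2$. The points $0$ and $1$ are non-isolated points of $W_j$. Let $W_j^\flat$ be $W_j$ without the piece $m=1$, which is the piece containing $1$. When $I_j=\Sigma_j$ we write $\Lambda_j$ and $\Lambda_j^\flat$ for these sets. As the $I_j$ shrink, $W_j^\flat$ converges to $\Lambda_j^\flat$.

\subsection{The separation of the angles}

Put $\kappa=\omega/\rho$. The angular coordinate of $P^{-1}(w)$ is
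$$\psi(w)=\arg w-\kappa\log|w|.$$
On a line $w=w_0(1+iv)$, $v\in\RR$, with $w_0\ne0$, it equals $\psi(w_0)+\vartheta(v)$, where $\vartheta(v)=\arctan v-\frac\kappa2\log(1+v^2)$. The function $\vartheta$ increases from $-\infty$ to a maximum and then decreases to $-\infty$. We call the maximum of $\psi$ on the line its \emph{turning angle}.

For $x\in W_j^\flat$ let $\theta_j(x)+\max\vartheta$ be the turning angle of the line $\{\xi_j=x\}$. The function $\theta_j$ is strictly increasing, and
\begin{equation}\label{e:theta}
\theta_j(x)=-\arg(-C_j)-\kappa\log\frac{1-x}{|C_j|}+O(Z).
\end{equation}
All its values lie in $[-1,2]$, so we need not reduce them modulo $2\pi$.

\begin{Proposition}\label{Pro:angles}
For almost every parameter in $\cP$, the sets $\theta_j(\Lambda_j^\flat)$, $0\le j<N$, are pairwise disjoint.
\end{Proposition}

\begin{proof}
A point of $\Lambda_j$ has an address $(m_0,m_1,\dots)$, which is either infinite, or finite and followed by a repelling periodic point. Near any parameter the maps $\varphi_j^m(z_j\,\cdot)$ extend holomorphically, in the variable and the parameter, to a common neighborhood, with derivatives at most $2r_m$. Hence the point with a given address is an analytic function on $\cP$.

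\begin{Claim}
If $j\ne l$, $x\in\Lambda_j^\flat$ and $x'\in\Lambda_l^\flat$, then $\theta_j(x)-\theta_l(x')$ is not identically zero on $\cP$.
\end{Claim}

\begin{proof}[Proof of the Claim]
Keep $n$ and the addresses fixed, take $s_0=e_0(\omega)$, and let $\omega\to0$. Call a quantity \emph{negligible} if it is smaller than every power of $\omega$. By Lemma~\ref{Lem:model} and \eqref{e:close}, the differences $s_j^2-s_l^2$, $s_{j+1}^2-s_{l+1}^2$ and $\tau_j-\tau_l$ are not negligible.

For $v=O(\log(1/\omega))$, formula \eqref{e:f2} gives
$$f_j^2(e^{v_0+v})=e^{v_0+v}\,(a\,e^{\varepsilon v}\sin\omega v+\text{negligible}),\qquad a=|f_j'(1)C_j|e^{\varepsilon v_0}.$$
By \eqref{e:H}, $\log a=H(C_{j+1})-\pi b/2$. So for fixed $i\ge1$ the interval $\varphi_j^{2i}([-2z_j,2z_j])$ is located at $v=v_i$, up to a negligible error, where
$$v_1=0,\qquad \rho v_{i+1}+\log(a\sin\omega v_{i+1})=v_i .$$
Each $v_i$ is a non-increasing function of $a$, and $v_i/\log(1/\omega)\to i-1$.

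Suppose the address of $x$ begins with $2i+1\ge3$. Then $1-x$ equals $e^{v_0+v_i}/|f_j'(1)|$ with negligible relative error, and \eqref{e:theta} becomes
$$\theta_j(x)=\pi/2+\kappa(\log a-v_i)+\text{negligible}.$$
Two such values with different $i$ are different for small $\omega$. Two such values with the same $i$ differ by at least $\kappa\omega^2|s_{j+1}^2-s_{l+1}^2|/2$, up to a negligible error.

In all other cases $x$ is negligible or lies in $\Sigma_j$, and
$$\theta_j(x)/\omega=\tau_j-\log(1-x)+o(1).$$
In particular $\theta_j(x)\to0$, which separates these cases from the previous one. As $n$ is large, the limit of $\theta_j(x)/\omega$ is close to one of the numbers
\begin{gather*}
-2,\quad-1,\quad0,\quad1,\qquad \log2-1,\quad\log2,\quad\log2+1,\\
-2-\log(1-x_*)\in(-1.92,-1.89),\qquad -2-\log x_*\in(0.30,0.53).
\end{gather*}
These nine numbers are distinct. If $x$ and $x'$ give the same one, then $j$ and $l$ have the same type. This type is $0$ or $-1$, since the other two occur only once. So $x$ and $x'$ are both negligible, or both fixed points. Then, up to negligible errors, the two angles are the values at $\tau_j$ and $\tau_l$ of one function of $\tau$, whose derivative is $\omega(1+o(1))$. They are therefore different.
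\end{proof}

Now work on a small complex ball of parameters, with the supremum norm. Give a finite word $(m_0,\dots,m_i)$ the weight $\prod_l(2r_{m_l})$. Since $\sum_m(2r_m)^{1/4}<1$, there are $O(r^{-1/4})$ words of weight at least $r$. Given an address, take its longest prefix of weight at least $r$. If the next digit is $O(\log(1/r))$, that digit determines the point up to $O(r)$. Otherwise the point is within $O(r)$ of the point given by the prefix followed by a repelling periodic point. So the family of differences $d=\theta_j(x)-\theta_l(x')$ can be covered by $O(r^{-2/3})$ balls of radius $r$.

By the Claim, at any zero of such a $d$ some partial derivative $\partial^\gamma d$, possibly $d$ itself, vanishes and has non-zero gradient. Fix $\gamma$, a positive lower bound for this gradient, and a smaller real ball. By Cauchy's inequality, the zeros which come from one ball of the covering lie in a set of area $O(r)$. So all these zeros lie in a set of area $O(r^{1/3})$, for every small $r$. A countable union finishes the proof.
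\end{proof}

\section{The conjugacy of the return maps}

Fix $n$ large and a parameter satisfying both Proposition~\ref{Pro:sink} and Proposition~\ref{Pro:angles}. Fix neighborhoods $I_j$ so small that the sets $\theta_j(W_j^\flat)$, $0\le j<N$, are disjoint. From now on constants may depend on these choices.

\subsection{The vector field}

On $\RR\times\CC$ consider $\dot x=v(x)$, $\dot w=-\mu w$. Here $v$ is smooth, $v(x)=x$ on $[-100,100]$, $v(x)=-x$ near infinity, and the only other zeros of $v$ are simple zeros at $\pm200$. The function $\mathcal L=|w|^2-\int_0^xv$ decreases along regular orbits. Let $S$ be a large level sphere of $\mathcal L$, and let $S'$ be a small level sphere around $(200,0)$. The block between them contains the saddle-focus $\sigma=0$ and one attracting singularity.

The stable manifold of $\sigma$ cuts $S$ in the \emph{equator}. The lower open hemisphere flows to the attracting singularity. The upper open hemisphere $S^+$ flows diffeomorphically onto $S'$ minus a point. Transport the coordinates $(x,\psi)$ and $w$ to $S$ and $S'$ along the flow, and rescale them so that they are defined for $|x|\le3$ and $|w|\le4$. The transition map is still $P$, and we keep this name on all of $S^+$.

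Let $\delta>0$ be very small, and put
$$Q=[-2,2]\times[-\delta,\delta],\qquad Q^+=Q\cap S^+ .$$
Then $P(Q^+)$ lies in a small neighborhood of $[0,2]$. Glue $S'$ to $S$ by a diffeomorphism $G$ which near $D$ equals $(\xi_0,\pm\delta^2\Im w)$. We choose the sign so that the resulting manifold is $S^2\times S^1$. The return map is $F=G\circ P:S^+\to S$. Its inverse sends the disc $S\setminus\operatorname{int}G(D)$ into its own interior. We choose $G$ outside a neighborhood of $D$ so that all backward orbits in this disc converge to one hyperbolic repelling fixed point, which we call the \emph{source}. This defines a smooth vector field $X$ on $S^2\times S^1$.

Let $Y$ be $C^{1+\alpha}$ close to $X$. Use the coordinates given by Lemma~\ref{Lem:linear}, normalized so that $G(0)=(1,0)$. Then $P$ has the same form with a nearby $\mu$, and $u=G|D$ is a link to which Proposition~\ref{Pro:holder} applies. We mark the data of $\cR^ju$ with hats. The symbols $f_j,z_j,\varphi_j,W_j$ still refer to the fixed cycle. Put $\psi_j=\sum_{i<j}\hat\eta_i(1)$ and
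$$G_j=(\hat\xi_j,\psi_j+\hat\eta_j),\quad F_j(x,\psi)=G_j(x^\mu e^{i(\psi-\psi_j)}),\quad E_j(x,\psi)=(x/\hat z_j,\psi).$$
The definition of $\cR$ says that
\begin{equation}\label{e:levels}
G_{j+1}(w)=E_jF_jG_j(\hat q_jw),\qquad F_{j+1}=E_jF_j^2E_j^{-1}.
\end{equation}
So $F_j:Q^+\to Q$ is a rescaling of $F^{2^j}$ on
$$Q_j^+=(0,2\hat z_0\cdots\hat z_{j-1}]\times[-\delta,\delta].$$
We call this rescaled picture \emph{level $j$}. On compact subsets of $\{x>0\}$, the first component of $F_j$ and its $x$-derivative are close to $f_j$ and $f_j'$, and its $\psi$-derivative is bounded. The second component is $O(\delta^2)$ in $C^1$. All this is uniform in $j$.

By Lemma~\ref{Lem:interval}, each level of type $-2$ contains an attracting fixed point of $F_j$. Hence \emph{$Y$ has infinitely many sinks}. Moreover, a periodic orbit of $F$ other than the source has a deepest level. There it continues one of the orbits of Lemma~\ref{Lem:interval}(2), so it is hyperbolic.

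\subsection{The leaves}

Let $J_j=I_j\cup\bigcup_{m\ge0}\varphi_j^m([-2z_j,2z_j])$. It is a finite union of intervals. We call $[-2z_j,2z_j]$ its central interval.

\begin{Lemma}\label{Lem:leaves}
For each $j\ge0$ there is a homeomorphism $(x,\psi)\mapsto(\gamma_{j,x}(\psi),\psi)$ of $Q$, with uniformly Lipschitz functions $\gamma_{j,x}$. Call the graph of $\gamma_{j,x}$ the \emph{leaf} of level $j$ with \emph{label} $x$. Then:
\begin{enumerate}
\item For $|x|\le2z_j$, the map $E_j$ sends the leaf $x$ onto the leaf $x/z_j$ of level $j+1$.
\item For all other $x\in J_j$, the leaf $x$ is the local preimage under $F_j$ of the leaf $f_j(x)$.
\item The homeomorphisms are uniformly close to the identity if $\delta$ is small and $Y$ is close to $X$. They depend continuously on $Y$, uniformly in $j$. As $j\to\infty$ in a residue class modulo $N$, they converge to a homeomorphism.
\end{enumerate}
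\end{Lemma}

\begin{proof}
Consider the map on the disjoint union of the $J_j$ given by $(j,x)\mapsto(j+1,x/z_j)$ on central intervals, and by $(j,x)\mapsto(j,f_j(x))$ elsewhere. By Lemma~\ref{Lem:interval} it expands uniformly along long orbit segments. So, in suitable smooth coordinates on the $N$ copies of $[-2,2]$, it expands at each step. We use these coordinates in the proof.

Consider families of graphs $\gamma_{j,x}$ which are continuous and non-decreasing in $x$, uniformly close to $x$, and Lipschitz with a large fixed constant. Define a new family as follows. On $J_j$ take the preimages described in (1) and (2). At $\pm2$ take vertical lines. On the remaining intervals interpolate linearly. Because of the expansion, and because the second component of $F_j$ is small in $C^1$, this operation preserves the class of families and contracts the supremum distance. Take its fixed point.

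It is strictly increasing on the intervals of interpolation. If two of its graphs met, the interval between their labels would therefore stay in the sets $J_j$ under all iterates, contrary to the expansion. So we have homeomorphisms. Item (3) follows from Proposition~\ref{Pro:holder} and the continuous dependence of the fixed point, since the same construction applies to the limit maps.
\end{proof}

A label with no stated level refers to level $0$. The leaf with label $0$ lies on the equator. Put
$$\Pi_j(x)=\varphi_0\big(z_0\,\varphi_1(z_1\cdots\varphi_{j-1}(z_{j-1}x)\cdots)\big),\qquad \Pi_0=\mathrm{id}.$$
By \eqref{e:levels} and Lemma~\ref{Lem:leaves}, for $w\in D$,
\begin{equation}\label{e:label}
\begin{gathered}
\text{if $G_j(w)$ has label $x$ in level $j$,}\\
\text{then $G(\hat q_0\cdots\hat q_{j-1}w)$ has label $\Pi_j(x)$.}
\end{gathered}
\end{equation}
In particular $G(0)$ has label $1$. We have $\Pi_j(x)\in W_0$ if and only if $x\in W_j$, and $W_0\setminus\{1\}$ is the disjoint union of the sets $\Pi_j(W_j^\flat)$.

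Call a leaf, and each of its points, \emph{marked} if its label belongs to the closed set
$$L=\{0\}\cup\bigcup_{j\ge0}z_0\cdots z_{j-1}\,\varphi_j(W_j)\subset W_0 .$$

\begin{Lemma}\label{Lem:marked}
A point $p\in Q^+$ is marked if and only if the label of $F(p)$ is in $W_0$. If $p$ has label $z_0\cdots z_{j-1}\varphi_j(x)$ with $x\in W_j$, then $F(p)$ has label $\Pi_j(x)$.
\end{Lemma}

\begin{proof}
Work in the level $j$ where the label of $p$ lies in $(2z_j,2]$. By Lemma~\ref{Lem:interval}(1) and the inclusion $\varphi_j(W_j)\subset\operatorname{int}J_j$, the set $f_j((2z_j,2]\setminus J_j)$ is at positive distance from $W_j$. So, by Lemma~\ref{Lem:leaves}, $F_j(p)$ has a label $x\in W_j$ exactly when $p$ has the label $\varphi_j(x)$. Now apply \eqref{e:label}.
\end{proof}

In a level of type $-2$, call the region between the two strips over $\varphi_j(I_j)$ the \emph{sink strip}. It is bounded by marked leaves.

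\begin{Lemma}\label{Lem:shrink}
The return map has the following properties.
\begin{enumerate}
\item $\sup_{i\ge1}\operatorname{diam}F^i(Q_j^+)\to0$ as $j\to\infty$, where $F^i$ is applied on its domain.
\item On each marked leaf in $Q^+$, the map $F$ contracts the coordinate $\psi$ by a factor at most $1/2$.
\item The diameter of the $i$-th image of a sink strip tends to $0$ as $i\to\infty$.
\item For each $j$ there is a bound on the length of orbit segments in $Q^+\setminus Q_j^+$ which avoid marked leaves and sink strips.
\end{enumerate}
\end{Lemma}

\begin{proof}
For (1) it suffices to take $i\le2^j$. Then $F^i(Q_j^+)$ lies in the image of $D$ under $j$ maps of the form $w\mapsto\hat q_lw$ or $w\mapsto\hat T_l(\hat q_lw)$, followed by $G$. Each of these $j$ maps is a strong contraction of $D$. Item (2) holds because $\hat\eta_0=O(\delta^2)$ in $C^1$.

By Lemma~\ref{Lem:interval}, the labels of a sink strip form a trapping interval in the basin of the attracting fixed point. This gives (3). Remove from $[2z_l,2]$ the interior of $\varphi_l(I_l)$ and, for the type $-2$, this interval. The closure of what remains contains no complete forward orbit of $f_l$. So an orbit as in (4) makes a bounded number of $F_l$-steps before it leaves $Q^+$ or passes to a deeper level. This gives (4).
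\end{proof}

\subsection{The homeomorphism near the singularity}

From now on $F,G,P$ belong to $Y$, and the corresponding objects of $X$ carry a prime. We pull leaves and labels back to $D$ by $G$ and $G'$. Let $R_0=[-\frac18,\frac{17}8]+i[-\frac18,\frac18]$.

\begin{Lemma}\label{Lem:gamma}
There is an embedding $\Gamma$ of a fixed neighborhood of $R_0$ into $D$ which fixes $0$, sends leaves of $Y$ to leaves of $X$, and preserves the labels in $W_0$. The map $P'^{-1}\Gamma P$ extends continuously to the equator, where it is a homeomorphism. Both maps tend uniformly to the identity as $Y\to X$.
\end{Lemma}

\begin{proof}
\emph{Straightening.} By \eqref{e:label}, the leaves in $\hat q_0\cdots\hat q_{j-1}D$ are, after rescaling, the curves $\hat\xi_j=\gamma_{j,x}(\psi_j+\hat\eta_j)$. By Proposition~\ref{Pro:holder}, the directions of their chords differ from one another by an exponentially small amount. The rectangles are nested neighborhoods of $0$, so the directions converge at $0$ to a limit $ie$, where $|e|=1$ and $e$ is near $1$.

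Move points parallel to $e$ so that the leaf through $ey$, $y\in\RR$, goes to the line $\ell_y=e(y+i\RR)$. This is an embedding $\mathcal S$ with $\mathcal S(w)=w+o(|w|)$, uniformly in $Y$. In particular $\psi(\mathcal S(w))-\psi(w)\to0$ as $w\to0$. The turning angle of $\ell_y$ has the real lift
$$\Theta(y)=\arg e-\kappa\log|y|+\max\vartheta\qquad(\text{plus }\pi\text{ if }y<0).$$

\emph{The map of the equator.} Let $y(x)$ correspond to the label $x$, and let $j\to\infty$ in a residue class. By Lemma~\ref{Lem:leaves}(3), the rescaled leaves converge to distinct parallel lines. So the functions $x\mapsto\Theta(y(\Pi_jx))$ on $W_j^\flat$ converge modulo $2\pi$ to a continuous strictly increasing function. The convergence is uniform in $x$ and $Y$, and the limit is close to $\theta_j+\max\vartheta$.

By the choice of the $I_j$, the images of the $N$ limit functions are disjoint, and they interlace in the same way for $Y$ and for $X$. So there is a circle homeomorphism $\chi$ which carries the limit functions of $Y$ to those of $X$, and which tends to the identity as $Y\to X$. We use the lift of $\chi$ close to the identity.

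The quantity $\Theta'(y'(x))-\chi(\Theta(y(x)))$, $x\in W_0\setminus\{1\}$, is small modulo $2\pi$. Its change across two consecutive levels on the same side of $1$ is small as a real number, since the ratios of the scales are close for $Y$ and $X$. By induction on the level it is small as a real number, and it tends to $0$ as $x\to1$. Interpolating this quantity linearly in $\chi(\Theta(y))$, we extend $y(x)\mapsto y'(x)$ to an increasing homeomorphism $\mathsf k$ of $\RR$ such that
\begin{equation}\label{e:k}
\Theta'(\mathsf k(y))-\chi(\Theta(y))\ \text{ is uniformly small and tends to $0$ as $y\to0$.}
\end{equation}

\emph{The map of the plane.} A point of $\ell_y$, $y\ne0$, is determined by the number $d=\Theta(y)-\psi\ge0$ and by the side of the turning point on which it lies. Send it to the point of $\ell'_{\mathsf k(y)}$ on the same side with
$$d'=\Theta'(\mathsf k(y))-\chi(\Theta(y)-d)\qquad\text{for }d\ge1,$$
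and with $d'$ proportional to $d$ for $d\le1$. Send each half of $\ell_0$ to the corresponding half of $\ell_0'$ by the rule $\psi'=\chi(\psi)$.

This defines a bijection $\Gamma_0$ of the plane fixing $0$. It is continuous along $\ell_0\setminus\{0\}$, since the rule $\psi'=\chi(\psi)$ holds nearby. It is continuous at $0$, since $w\to0$ means $\psi\to+\infty$. By \eqref{e:k}, $\psi'(\Gamma_0(w))-\chi(\psi(w))$ is uniformly small and tends to $0$ as $w\to0$. So $\Gamma=\mathcal S'^{-1}\Gamma_0\mathcal S$ has all the required properties, and the map of the equator is $\chi$.
\end{proof}

\subsection{The conjugacy}

As for geometric Lorenz attractors \cite{GuW79}, we define the conjugacy on a fundamental domain and then use the contraction of leaves.

\begin{Proposition}\label{Pro:conjugacy}
If $Y$ is close enough to $X$, there is a homeomorphism $h$ of $S$ which sends the equator and the hemispheres of $Y$ to those of $X$, and satisfies $hF=F'h$ on $S^+$.
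\end{Proposition}

\begin{proof}
We use the label and $\psi$ as coordinates on $Q$. Put
$$R=\mathcal S^{-1}(eR_0),\qquad Q_*=[-\tfrac32,\tfrac32]\times[-\tfrac\delta2,\tfrac\delta2],\qquad Q_*^+=Q_*\cap S^+ .$$
Then $P(Q_*^+)\subset\operatorname{int}R$ and $G(R)\subset\operatorname{int}Q_*$. The set $G(R)$ is bounded by two leaves and by two graphs over an interval of labels containing $[0,\max L]$. Let
$$g=G'\Gamma G^{-1}\ \text{ on }G(R),\qquad \tilde g=P'^{-1}\Gamma P\ \text{ on }\overline{P^{-1}(R)}.$$
Thus $gF=F'\tilde g$.

Over $[0,\max L]$, the images under $g$ of the top and bottom of $G(R)$ are adapted to $L$. We claim that so are the arcs $\gamma(x)=\tilde g(x,\pm\delta/2)$. Consider $\gamma$ on $[0,\frac32]$. It stays in $Q$ and crosses every marked leaf, because $\tilde g$ is close to the identity. By Lemma~\ref{Lem:marked}, $\gamma(x)$ is marked exactly when $x\in L$, and for such $x>0$ the points $F'(\gamma(x))$ and $F(x,\pm\delta/2)$ have the same label.

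A label other than $1$ is the image of finitely many marked leaves, with the same labels for $Y$ and $X$. By counting, $\gamma$ meets each of these leaves exactly once. It must meet them in order, so $\gamma(x)$ has label $x$ for the corresponding $x$. These $x$ are dense in $L$, and the claim follows.

The four arcs are disjoint and keep their vertical order. Define $h_0$ to be $g$ on $G(R)$, and $\tilde g$ on the closure of $P^{-1}(R)\setminus Q_*$. Extend it by Lemma~\ref{Lem:arcs} to the two parts of $Q_*\setminus G(R)$ over $[0,\max L]$. Extend it by the Schoenflies theorem to the right end of $Q_*\setminus G(R)$, and to the lower hemisphere minus $G(R)$.

Let $\Delta=S\setminus\operatorname{int}G(R)$. Now $h_0$ is defined outside the interior of $F^{-1}(\Delta)$, and $h_0F=F'h_0$ on the boundary of this disc. Extend it by the rule $h_0=F'^{-1}h_0F$, and send the source to the source. We obtain a homeomorphism of $S$ which preserves the equator and the marked leaves in $Q_*$, and satisfies $h_0F=F'h_0$ on $S^+\setminus\operatorname{int}Q_*$.

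Define inductively
$$h_{m+1}=F'h_mF^{-1}\ \text{ on }F(Q_*^+),\qquad h_{m+1}=h_0\ \text{ elsewhere.}$$
The two formulas agree on the boundary of the closed disc $F(Q_*^+)\cup\{G(0)\}$. By induction and Lemma~\ref{Lem:marked}, each $h_m$ is a homeomorphism which preserves the equator and the marked leaves in $Q_*$. So it also preserves the regions between marked leaves.

We show that $(h_m)$ is uniformly Cauchy. Fix a large $j$, then an integer $i_0$ much larger than the bound in Lemma~\ref{Lem:shrink}(4), and then $m_0\gg i_0$. If $p$ does not have $m_0$ successive preimages $p_{-1},\dots,p_{-m_0}$ in $Q_*^+$, then $h_m(p)$ is constant for $m\ge m_0$. Otherwise
$$h_m(p)=F'^{\,i}h_{m-i}(p_{-i})\qquad(i\le m_0\le m),$$
and there are three cases.
\begin{enumerate}
\item Some $p_{-i}$ lies in $Q_j^+$. Then $h_m(p)\in F'^{\,i}(Q'^{\,+}_{j-1})$, which is small by Lemma~\ref{Lem:shrink}(1).
\item The point $p_{-i_0}$ is marked. Then so are the earlier points. By Lemma~\ref{Lem:shrink}(2), all $h_{m-i_0}(p_{-i_0})$ lie in a set of diameter $O(2^{i_0-m_0})$. Its image is small, because $F'^{\,i_0}$ is uniformly continuous on its domain.
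\item Neither case occurs. Then $p_{-i_0},\dots,p_{-1}$ are all unmarked, so some $p_{-i}$ with $i$ large lies in a sink strip of level less than $j$. Lemma~\ref{Lem:shrink}(3) applies.
\end{enumerate}
In each case all $h_m(p)$, $m\ge m_0$, lie in a set of uniformly small diameter. The same argument applies to the inverses. So $h_m$ converges to a homeomorphism $h$, which is the required conjugacy.
\end{proof}

\section{The final proof of Theorem \ref{Thm:main}}

\paragraph{We first take $M=S^2\times S^1$.}
We know that $X$ has infinitely many sinks. Let $Y$ be $C^{1+\alpha}$ close to $X$. After a smooth conjugacy close to the identity it has the same singularities as $X$. Then $\mathcal L$ decreases along its regular orbits in the block.

Let $h$ be given by Proposition~\ref{Pro:conjugacy}. In the block, send the $Y$-orbit entering at $p\in S$ to the $X$-orbit entering at $h(p)$, preserving the value of $\mathcal L$. Match the two unstable separatrices of $\sigma$ in the same way, and fix the singularities.

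This bijection is continuous. Indeed, orbits entering near the equator stay near $W^s(\sigma)$ and the separatrix on the corresponding side. On this set a point is determined by the value of $\mathcal L$ and, on $W^s(\sigma)$, by its entrance point. The map is compatible with the gluing because $hF=F'h$. So it is a topological equivalence.

\paragraph{Now we take $M=S^3$.}
Let $\mathbb T$ be a small torus, transverse to $X$, around the repelling periodic orbit through the source. The equivalence induces a homeomorphism of $\mathbb T$. The annulus $\Delta\setminus F^{-1}(\Delta)$ is a fundamental domain for the orbits crossing $\mathbb T$. As $Y\to X$, the map $h$ tends to the identity on the boundary of this annulus. It also does so on an arc crossing the annulus, which runs in the closure of $P^{-1}(R)\setminus Q_*$ and then along the leaf $0$. Hence the homeomorphism of $\mathbb T$ acts trivially on the fundamental group.

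Both sides of $\mathbb T$ are solid tori. Replace the repelling one by another solid torus around a hyperbolic repelling periodic orbit, with meridian and longitude exchanged. The manifold becomes $S^3$. A perturbation of the new vector field agrees, on the part that we kept, with a perturbation of the old one, so we have an equivalence there. The induced homeomorphism of $\mathbb T$ preserves the new meridian. It therefore lifts to a conjugacy of the return maps on a punctured meridian disc, and this conjugacy extends to the puncture. So the equivalence extends over the new solid torus.

\paragraph{Finally let $M$ be arbitrary.}
Remove from $S^3$ a small ball around the attracting singularity. There remains a ball $\mathbb B$ on whose boundary the vector field points outwards. On $M$ take a Morse--Smale gradient vector field with a repelling singularity such that all orbits leaving it, except one orbit $o$, converge to an attracting singularity. One gets this by creating a cancelling pair of critical points in a basin of attraction. Replace a small ball around the repelling singularity by $\mathbb B$. Glue it so that $o$ comes directly from a point of the open lower hemisphere of $S$ outside $Q$. This defines the vector field on $M$.

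For a small perturbation, we have constructed an equivalence on $\mathbb B$. Outside $\mathbb B$ there is an equivalence close to the identity, since Morse--Smale vector fields are structurally stable \cite{PaS70}. The extension of $h_0$ to the lower hemisphere minus $G(R)$ was arbitrary, so we can make the two induced homeomorphisms of $\partial\mathbb B$ agree near the continuation of $o$. They then differ only on a compact set of points whose orbits converge to an attracting singularity. We correct the outer equivalence along these orbits, and the two equivalences fit together. This proves Theorem~\ref{Thm:main}. \qed

\end{document}
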